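\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\ext}{\mathrm{ext}}
\DeclareMathOperator{\supp}{supp}

\title[$N$-body dynamics of galaxies]{The Newtonian $N$-body problem as a limit of the Vlasov--Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the Newtonian $N$-body problem from the three-dimensional gravitational Vlasov--Poisson system. Nearly spherical galaxies of arbitrary masses follow any collision-free $N$-body orbit when the ratio $\eps$ of their size to their distance tends to zero. For initially spherical galaxies the error is $O(\eps^5)$, which is optimal, and no star escapes during almost $\eps^{-3/4}$ orbital periods, provided the centers stay apart. We also show that rigidly rotating binaries are stable for long times, and that rigidly rotating systems of galaxies are nonlinearly unstable whenever the underlying point mass configuration is spectrally unstable.
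\end{abstract}

\maketitle

\section{Introduction}
The subject of this paper is the gravitational Vlasov--Poisson system on $\R^3\times\R^3$,
\begin{equation}\label{VP}
\partial_tf+v\cdot\nabla_xf-\nabla\phi_f\cdot\nabla_vf=0,\qquad \phi_f=-\frac1{|\cdot|}*\rho_f,\qquad \rho_f=\int f\dd v .
\end{equation}
Every bounded, nonnegative, compactly supported datum launches a unique global solution whose support is bounded on bounded time intervals \cite{Pf,Sch,LP,Lo}. It is transported by the measure-preserving flow of $\ddot x=-\nabla\phi_f$. It conserves the momentum, and also
\[
\cH(f)=\frac12\iint|v|^2f-\frac1{8\pi}\|\nabla\phi_f\|_{L^2}^2,\qquad \cJ(f)=\iint (v\cdot Ax)f,\qquad \mu_f(a)=|\{f>a\}|,
\]
where $Ax=(-x_2,x_1,0)$ and $a>0$.

By a \emph{spherical model} we mean a nonzero, compactly supported, spherically symmetric steady state
\[
Q(y,w)=F(e(y,w)),\qquad e(y,w)=\tfrac12|w|^2+\phi_Q(y),
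\]
where $F$ is continuous, vanishes on $[e_*,\infty)$ for some $e_*<0$, and is $C^1$ with $F'<0$ on $(-\infty,e_*)$. Examples are the King models and the polytropes $F(u)=(e_*-u)_+^k$, $0<k<\frac72$; see \cite{BT}. Changing $F$ well below $\min\phi_Q$, we may assume that its inverse $F^{-1}$ is defined on $(0,\infty)$. Following work on particular models, such as \cite{GR1,GR2,GL}, Lemou, M\'ehats and Rapha\"el \cite{LMR} proved that each spherical model is orbitally stable on its own.

We are interested in several of them. Fix spherical models $Q_j=F_j(e_j)$, $j=1,\dots,N$, with masses $m_j$ and cut-off energies $e_{*,j}$, fix $K>\max_j\|Q_j\|_{L^\infty}$, and consider data
\begin{equation}\label{A1}\tag{A1}
f^0=\sum_{j=1}^Nf_j^0,\qquad 0\le f_j^0\le K,\qquad f_j^0\ne0 .
\end{equation}
Let $f_j(t)$ be the image of $f_j^0$ under the flow of $f$, and set
\[
M_j=\iint f_j,\qquad (X_j,V_j)=\frac1{M_j}\iint(x,v)f_j,\qquad g_j(t,y,w)=f_j(t,X_j+y,V_j+w).
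\]
If the distances are of order $\eps^{-1}$, the natural variables for the centers are
\[
s=\eps^{3/2}t,\qquad q_j=\eps X_j,\qquad p_j=\eps^{-1/2}V_j=q_j',
\]
where a prime denotes $\mathrm d/\mathrm ds$. Indeed, $\eps^{-3/2}f(\eps^{-3/2}s,\eps^{-1}x,\eps^{1/2}v)$ solves \eqref{VP} again and consists of galaxies of mass $M_j$ and size $\eps$ located at the points $q_j$. One therefore expects the limit $\eps\to0$ to be described by
\begin{equation}\label{NB}
q_j''=\cN_j(q):=\sum_{k\ne j}M_k\frac{q_k-q_j}{|q_k-q_j|^3}.
\end{equation}
Formal tidal theory predicts that the internal structure of nonrotating bodies enters only at order $\eps^5$. This is known as effacement, see \cite{Da}.

The stability of the individual galaxies does not justify this limit. One orbital period lasts $\eps^{-3/2}$ internal crossing times, far beyond the range of Gronwall estimates. Moreover, a sum of galaxies does not minimize the energy, since stars that pass from one galaxy into another can release energy there.

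The link between \eqref{VP} and \eqref{NB} was described by Campos, del Pino and Dolbeault \cite{CDD}, who established it for one class of orbits: they constructed rigidly rotating solutions of \eqref{VP} near relative equilibria of \eqref{NB}. Rigidly rotating binaries were constructed for fluid stars by McCann \cite{Mc}, and studied for both stars and galaxies by Jang and Seok \cite{JS}. To our knowledge, the limit has remained open for general orbits and for the initial value problem.

More is known for other equations. For the Hartree equation we mention the point particle limit of \cite{FTY}, the multisolitons along unbounded orbits of \cite{KMR,Wu1}, and the finite-time result for elliptic orbits of \cite{Wu2}. Encounters of two incompressible bodies are analysed in \cite{MS}. For the planar Euler equations, the point vortex system was derived by Marchioro and Pulvirenti \cite{MP}, and Meyer \cite{Me} proved confinement of almost circular vortices on algebraic time scales.

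In this paper we derive \eqref{NB} for all spherical models and all collision-free orbits. We measure perturbations by the usual energy--Casimir distance (see \cite{GR1,GR2}),
\begin{equation}\label{defd}
d(g,Q)^2=\iint\mathsf h(g,e),\qquad \mathsf h(\alpha,u)=\int_{F(u)}^{\alpha}\big(u-F^{-1}(a)\big)\dd a\ge0 .
\end{equation}
For a King model and $0\le g\le K$, this is comparable to $\|g-Q\|_{L^2}^2+\iint(e-e_*)_+g$. Fix $b,b'>0$ with $4b\le\min_j|e_{*,j}|$. We assume that the stars are initially bound to their galaxies and that the galaxies are close to the models:
\begin{align}
&\supp g_j(0)\subset\{e_j\le-3b\}\quad\text{for all }j,\label{A2}\tag{A2}\\
&\sum_jd(g_j(0),Q_j)\le\delta,\qquad\max_j|p_j(0)|\le K.\label{A3}\tag{A3}
\end{align}
No smoothness or symmetry is required. Collisions are excluded by the condition
\begin{equation}\label{A4}\tag{A4}
|q_i-q_j|\ge b'\quad\text{for all }i\ne j .
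\end{equation}

\begin{theorem}\label{T1}
There are $\eps_0,c_0,C>0$, depending only on the models, $K$, $b$ and $b'$, with the following property. Assume \eqref{A1}--\eqref{A3} with $0<\eps\le\eps_0$ and $0\le\delta\le\eps^{3/2}$, and let
\begin{equation}\label{defS}
S=c_0\min\left\{\frac{\eps^{3/2}}{\delta|\log\eps|},\ \frac{\eps^{-3/4}}{|\log\eps|^{1/2}}\right\}.
\end{equation}
If $0\le s\le S$ and \eqref{A4} holds on $[0,s]$, then at the time $t=\eps^{-3/2}s$ we have, for all $j$,
\begin{gather}
\supp g_j\subset\{e_j\le-2b\},\qquad d(g_j,Q_j)\le C\big(\delta+\eps^3(1+s)\big),\label{conf}\\
|q_j''-\cN_j(q)|\le C\big(\eps^2\delta+\eps^5(1+s)\big).\label{force}
\end{gather}
\end{theorem}

The set $\{e_j\le-2b\}$ is compact, so no star leaves its galaxy. Unlike the other assumptions, \eqref{A4} concerns positive times. It holds automatically in the following situations.

\begin{theorem}\label{T2}
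Let $q^*$ be a fixed solution of \eqref{NB} with masses $m_j$. Assume \eqref{A1}--\eqref{A3}, $M_j=m_j$ and $(q,q')(0)=(q^*,{q^*}')(0)$. Then the following holds for small $\eps$, with constants $c,C>0$ independent of $\eps$ and $\delta$.
\begin{itemize}
\item[a)] If $q^*$ is defined and collision-free on $[0,S_0]$ and $\delta=o(\eps^{3/2}/|\log\eps|)$, then \eqref{conf} holds on $[0,S_0]$ and
\[
\|q-q^*\|_{C^1([0,S_0])}\le C(\eps^2\delta+\eps^5).
\]
\item[b)] Suppose in addition that $\delta=0$ and that one of the tidal tensors
\[
T_j=-\sum_{k\ne j}m_k\big(\nabla^2|\cdot|^{-1}\big)\big(q_j^*(0)-q_k^*(0)\big)
\]
is nonzero, as is the case for every planar configuration with $N\ge2$. Then $\|q-q^*\|_{C^1([0,S_0])}\ge c\eps^5$.
\item[c)] If $N=2$, $q^*$ is a circular or elliptic Kepler orbit and $\delta\le\eps^{3/2}$, then \eqref{conf} holds on all of $[0,S]$ and $\|q-q^*\|_{C^1([0,S])}\le C\eps^{11/4}$. Here $b'$ is half the pericenter distance.
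\end{itemize}
\end{theorem}

In particular, in case a) the rescaled spatial density converges to $\sum_jm_j\delta_{q_j^*(s)}$. We do not claim that the exponents in \eqref{defS} are optimal.

\subsection{Stability and instability of rotating equilibria}
Let $\Omega=\eps^{3/2}$, and let $B_j$ be the ball $\{\phi_{Q_j}\le-b\}$. A \emph{family of rotating equilibria} consists of functions $\bar f=\sum_j\bar f_j$, depending on $\eps\to0$, such that
\begin{equation}\label{rot}
\bar f_j=F_j\Big(\tfrac12|v-\Omega Ax|^2+\phi_{\bar f}(x)-\tfrac12\Omega^2|Ax|^2+c_j\Big)\one_{B_j}(x-\bar X_j).
\end{equation}
Here $\bar M_j,\bar X_j,\bar V_j,\bar g_j$ are associated with $\bar f_j$ as above. We require that $c_j\to0$, that $\rho_{\bar g_j}\to\rho_{Q_j}$ uniformly, and that the $\eps\bar X_j$ converge to distinct points $\bar q_j$. For small $\eps$, the function $\bar f(\mathrm e^{-\Omega tA}x,\mathrm e^{-\Omega tA}v)$ then solves \eqref{VP}, and $\mathrm e^{sA}\bar q$ is a relative equilibrium of \eqref{NB} with masses $m_j$. Polytropic families of this kind are constructed in \cite{CDD}, for regular polygons and for every relative equilibrium that is nondegenerate up to rotations.

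For the variational approach to the stability of binaries we refer to \cite{Mc,JS}. These states minimize the energy only locally, among configurations with nearby support. The next theorem makes no assumption on the support at positive times. Write
\[
z(f)=\big(\eps(X_j-\bar X_j),\ \eps^{-1/2}(V_j-\bar V_j)\big)_{j=1}^N,\qquad \Delta(f)=\eps^{1/2}|z(f)|+\sum_jd(g_j,\bar g_j),
\]
where $d(g_j,\bar g_j)$ is given by \eqref{defd} on $B_j\times\R^3$, with the argument of $F_j$ in \eqref{rot} in place of $e$. Let $\mathbb G$ be the group generated by rotations and by translations in $x$ and $v$.

\begin{theorem}\label{T3}
For a family of rotating equilibria there are $c,C>0$ such that the following holds for all small $\eps$.
\begin{itemize}
\item[a)] Let $N=2$. Assume \eqref{A1}, \eqref{A2} and $\Delta(f^0)\le\delta$ with $0<\delta\le c\eps^{1/2}$. Then
\[
\supp g_j(t)\subset\{e_j\le-2b\}\quad\text{and}\quad\inf_{G\in\mathbb G}\Delta(f(t)\circ G)\le C\delta\qquad\text{for }0\le t\le\frac{c}{\delta|\log\delta|}.
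\]
\item[b)] Suppose that the linearization of \eqref{NB} at $\mathrm e^{sA}\bar q$, in the rotating frame, has an eigenvalue with positive real part. Then there are data with $g_j(0)=\bar g_j$ and $|z(f^0)|$ arbitrarily small for which $\inf_{G\in\mathbb G}|z(f(t)\circ G)|\ge c$ at some time $t>0$.
\end{itemize}
\end{theorem}

For $N=3$, part b) applies to all collinear configurations, and to the equilateral triangles with $27(m_1m_2+m_2m_3+m_3m_1)>(m_1+m_2+m_3)^2$; see \cite{SM}. We do not know whether binaries are stable for all time.

\subsection{Quantitative stability for the energy--Casimir functional}\label{sec12}
All three theorems use a quadratic stability estimate that survives small deformations of the model. Fix one spherical model $Q$, with $b$ and $K$ as above, and put $\Sigma=\{e\le-b\}$ and $B=\{\phi_Q\le-b\}$. We call $g$ \emph{admissible} if $0\le g\le K$ and $\supp g\subset\Sigma$. A \emph{$\nu$-profile} is a function
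\[
\bar g=F(\bar e)\one_B(y),\qquad\bar e=\tfrac12|w-\Omega Ay|^2+\Phi(y),\qquad|\Omega|+\|\Phi-\phi_Q\|_{C^1(B)}\le\nu .
\]
We set $h=\mathsf h(g,\bar e)\one_B(y)$ and $d(g,\bar g)^2=\iint h$.

\begin{theorem}\label{T4}
There are $\nu,d_0,\Lambda,C>0$ such that, for every $\nu$-profile $\bar g$ and every admissible $g$ with $\iint y(g-\bar g)=0$ and $d(g,\bar g)\le d_0$, the defect
\[
\cD(g,\bar g):=d(g,\bar g)^2-\frac1{8\pi}\|\nabla\phi_{g-\bar g}\|_{L^2}^2+\Lambda\|\mu_g-\mu_{\bar g}\|_{L^1(0,\infty)}^2
\]
satisfies $C^{-1}d(g,\bar g)^2\le\cD(g,\bar g)\le Cd(g,\bar g)^2$.
\end{theorem}

For $\bar g=Q$, quantitative estimates for the field and for the $L^1$-norm are given in \cite{LMR,Le}. We need to control $d$ itself, and we need the distribution functions to enter quadratically.

\subsubsection*{Organization and conventions}
Section \ref{sec2} contains the proof of Theorem \ref{T4}. Section \ref{sec3} begins with an outline of the dynamical argument and then proves Theorems \ref{T1}--\ref{T3}. The constants $c,C$, and those implicit in $\lesssim$, $\approx$ and $O(\cdot)$, may depend on the models, on $K,b,b'$ and on the reference orbit, but not on $\eps$, $\delta$ or time. A dot denotes $\mathrm d/\mathrm dt$.

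\section{Proof of Theorem \ref{T4}}\label{sec2}
We first prove a weighted bathtub inequality, which will also be the basis of the confinement estimate. We then reduce the theorem to the linear coercivity of \cite{LMR} by duality and compactness. Reductions of this type were used for spherically symmetric perturbations in \cite{GR2,GL}.

Let
\[
\Theta(u)=\int_{\R^3}\big(u-\tfrac12|w|^2\big)_+\dd w .
\]
This is a multiple of $u_+^{5/2}$, so it is $C^2$, and $\Theta'(u)=|\{\frac12|w|^2<u\}|$. We take $\nu$ so small that every $\nu$-profile satisfies
\begin{equation}\label{close}
\bar g\le K,\qquad\supp\bar g\subset\{e\le-3b\},\qquad|\bar e-e|\le b/4\ \text{ on }\Sigma .
\end{equation}
The densities $\rho_{\bar g}=\int_0^K\Theta'(F^{-1}(a)-\Phi)\dd a$ vanish near $\partial B$ and are uniformly Lipschitz. Hence
\begin{equation}\label{C2}
\|\nabla^2\phi_{\bar g}\|_{L^\infty}\lesssim1 .
\end{equation}
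For $y\in B$ we have $\bar g>a$ if and only if $\bar e<F^{-1}(a)$. Thus, for admissible $g$,
\begin{equation}\label{layer}
h=\int_0^K\big(\bar e-F^{-1}(a)\big)\big(\one_{g>a}-\one_{\bar g>a}\big)\dd a,
\end{equation}
and the integrand is nonnegative.

\begin{lemma}\label{Lbath}
Let $g$ be admissible and $\sigma(y)=\int|g-\bar g|\dd w$. Then
\begin{equation}\label{bath}
\sigma(y)^2\lesssim\int|w-W|\,h(y,w)\dd w\qquad\text{for all }y,W\in\R^3 .
\end{equation}
In particular,
\begin{equation}\label{basic}
\|\sigma\|_{L^2}+\|g-\bar g\|_{L^1}+\|\mu_g-\mu_{\bar g}\|_{L^1}+\|\nabla\phi_{g-\bar g}\|_{L^2}\lesssim d(g,\bar g).
\end{equation}
\end{lemma}

\begin{proof}
Fix $y\in B$ and $a\in(0,K)$, and let $\omega(w)=|w-W|\,|\bar e-F^{-1}(a)|$. We claim that
\begin{equation}\label{sublevel}
|\{\omega\le\lambda\}|\lesssim\lambda\qquad\text{for all }\lambda>0 .
\end{equation}
Use spherical coordinates centered at $\Omega Ay$, with an axis containing $W$, radius $r$ and polar angle $\vartheta$. Then $\omega\ge\frac12r|r^2-\beta|\sin\vartheta$ for some $\beta\in\R$. Distinguishing whether $2r\le\beta_+^{1/2}$ or not, one finds
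\[
r|r^2-\beta|\ge\tfrac13\min\big\{r^3,|r^3-\beta_+^{3/2}|\big\}.
\]
On each ray the set $\{\omega\le\lambda\}$ therefore has $r^2\mathrm dr$-measure $\lesssim\lambda/\sin\vartheta$. Since $1/\sin\vartheta$ is integrable on the sphere, \eqref{sublevel} follows.

Let $Z_a=\{w:\one_{g>a}\ne\one_{\bar g>a}\}$. By \eqref{sublevel}, $|Z_a|\le C\lambda+\lambda^{-1}\int_{Z_a}\omega$ for all $\lambda$, so $|Z_a|^2\lesssim\int_{Z_a}\omega$. As $\sigma(y)=\int_0^K|Z_a|\dd a$, the Cauchy--Schwarz inequality and \eqref{layer} give \eqref{bath}. Taking $W=0$ and using that $\Sigma$ is bounded, we obtain $\|\sigma\|_{L^2}\lesssim d$. This norm controls the other three terms in \eqref{basic}, because $\sigma$ is supported in $B$.
\end{proof}

We use the following result, written in our normalization of the Poisson equation.

\begin{proposition}[Generalized Antonov coercivity, {\cite[Section 3]{LMR}}]\label{Antonov}
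Let $Q$ be a spherical model. For $\psi\in\dot H^1(\R^3)$ and $\phi_Q(0)<u<0$ set
\[
(\Pi\psi)(u)=\frac{\int(u-\phi_Q)_+^{1/2}\psi\dd y}{\int(u-\phi_Q)_+^{1/2}\dd y}.
\]
Then
\[
\iint_{\{e<e_*\}}|F'(e)|\big(\psi(y)-(\Pi\psi)(e)\big)^2\le\frac1{4\pi}\|\nabla\psi\|_{L^2}^2,
\]
with equality only if $\psi=\mathbf c\cdot\nabla\phi_Q$ for some $\mathbf c\in\R^3$.
\end{proposition}

The upper bound in Theorem \ref{T4} follows from \eqref{basic}. Suppose that the lower bound fails. Then there are $\frac1n$-profiles $\bar g_n$ and admissible $g_n$ with $\iint y(g_n-\bar g_n)=0$ and $0<d_n:=d(g_n,\bar g_n)\le\frac1n$, such that
\begin{equation}\label{contra}
d_n^2-\frac1{8\pi}\|\nabla\phi_{g_n-\bar g_n}\|_{L^2}^2+n\|\mu_{g_n}-\mu_{\bar g_n}\|_{L^1}^2\le\frac{d_n^2}n .
\end{equation}

\textbf{Step 1.} By \eqref{basic}, a subsequence of $\varrho_n=\rho_{g_n-\bar g_n}/d_n$ converges weakly in $L^2(B)$ to some $\varrho$ with $\int y\varrho=0$. The Newtonian potential is compact from $L^2(B)$ to $C(B)$. Hence the potentials $\psi_n$ of $\varrho_n$ converge uniformly on $B$ to the potential $\psi$ of $\varrho$, and
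\[
\frac1{8\pi}\|\nabla\psi_n\|_{L^2}^2=-\frac12\int\psi_n\varrho_n\longrightarrow-\frac12\int\psi\varrho=\frac1{8\pi}\|\nabla\psi\|_{L^2}^2=:\beta .
\]
From \eqref{contra} we infer that $\beta\ge1$ and $\|\mu_{g_n}-\mu_{\bar g_n}\|_{L^1}=o(d_n)$.

\textbf{Step 2.} Extend $\Pi\psi$ by zero to $u\le\phi_Q(0)$. For $y\in B$ and $a\in(0,K)$ define the bounded functions
\[
\zeta=\psi(y)-(\Pi\psi)(F^{-1}(a)),\qquad u_n=F^{-1}(a)-\Phi_n(y).
\]
The integral of a function over a set is at least minus the integral of its negative part. Therefore
\begin{align*}
\int\big(\bar e_n-F^{-1}(a)+d_n\zeta\big)\big(\one_{g_n>a}-\one_{\bar g_n>a}\big)\dd w
&\ge-\Theta(u_n-d_n\zeta)+\Theta(u_n)-d_n\zeta\,\Theta'(u_n)\\
&=-\tfrac12d_n^2\,\zeta^2\,\Theta''\big(F^{-1}(a)-\phi_Q(y)\big)+o(d_n^2),
\end{align*}
uniformly in $y$ and $a$. We integrate over $B\times(0,K)$. By \eqref{layer} and Step 1, the left-hand side gives
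\[
d_n^2+d_n^2\int\psi\varrho_n-d_n\int_0^K(\Pi\psi)(F^{-1}(a))\,(\mu_{g_n}-\mu_{\bar g_n})\dd a=d_n^2\big(1-2\beta+o(1)\big).
\]
On the right-hand side we substitute $a=F(u)$ and note that $\Theta''(u-\phi_Q(y))\dd u$ is the image of $\mathrm dw$ under $w\mapsto e(y,w)$. With Proposition \ref{Antonov} we arrive at
\[
1-2\beta\ge-\frac12\iint_{\{e<e_*\}}|F'(e)|\big(\psi-(\Pi\psi)(e)\big)^2\ge-\beta .
\]

\textbf{Step 3.} Since $\beta\ge1$, equality holds throughout. Thus $\psi=\mathbf c\cdot\nabla\phi_Q$ and $\varrho=\mathbf c\cdot\nabla\rho_Q$. Now $0=\int y\varrho=-\mathbf c\int\rho_Q$ gives $\psi=0$, which contradicts $\beta\ge1$.\hfill\qedsymbol

\section{Proof of Theorems \ref{T1}, \ref{T2} and \ref{T3}}\label{sec3}

\subsection{Notation and outline of the argument}
We use two estimates. The first says that the galaxies exchange very little energy with the orbital motion as long as they are confined. The second says that a galaxy with a small defect changes the energy of each individual star very slowly, and so remains confined. Two of the techniques involved are used for planar vortices in \cite{Me}: controlling the defects through the point particle energy and the mean value property, and measuring confinement by an invariant of the unperturbed flow. In the kinetic setting the main difficulty is that even the most weakly bound stars may cross the core, so they cannot be treated by a far-field expansion.

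Write $\rho_j=\rho_{g_j}$, $\phi_j^{\ext}=\sum_{k\ne j}\phi_{f_k}$ and
\[
U(X,\rho)=-\sum_{i<j}\iint\frac{\rho_i(y)\rho_j(y')}{|X_i-X_j+y-y'|}\dd y\dd y'.
\]
Since the total self-force of each $f_j$ vanishes and $\iint yg_j=\iint wg_j=0$, we have
\begin{gather}
\dot X_j=V_j,\qquad M_j\dot V_j=-\nabla_{X_j}U(X,\rho),\label{centers}\\
\cH(f)=\sum_j\Big(\tfrac12M_j|V_j|^2+\cH(g_j)\Big)+U(X,\rho),\qquad\cJ(f)=\sum_j\Big(M_jV_j\cdot AX_j+\cJ(g_j)\Big).\label{split}
\end{gather}
The function $g_j$ is transported by the measure-preserving flow of
\begin{equation}\label{char}
\dot y=w,\qquad\dot w=-\nabla\phi_{g_j}(y)-\nabla\tau_j(y),
\end{equation}
where $\tau_j(y)=\phi_j^{\ext}(X_j+y)+\dot V_j\cdot y$ is the tidal potential. We denote the derivative along \eqref{char} by $D_t$. By \eqref{centers},
\begin{equation}\label{tide}
\nabla\tau_j(y)=\frac1{M_j}\int\rho_j(y')\big(\nabla\phi_j^{\ext}(X_j+y)-\nabla\phi_j^{\ext}(X_j+y')\big)\dd y'.
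\end{equation}

We compare $g_j$ with a $\nu$-profile $\bar g_j$ of mass $\bar M_j$ with $\iint y\bar g_j=0$. In Theorems \ref{T1} and \ref{T2} this is $Q_j$ itself. Put
\[
d=\sum_jd(g_j,\bar g_j),\qquad\cD=\sum_j\cD(g_j,\bar g_j),\qquad\hat\rho_j=\frac{M_j}{\bar M_j}\rho_{\bar g_j},\qquad r_j=\rho_j-\hat\rho_j,
\]
and $U_1=U(X,\rho)-U(X,\hat\rho)$. All estimates are first made under the bootstrap assumption
\begin{equation}\label{B}\tag{B}
\text{\eqref{A4} holds,}\qquad\text{all $g_j$ are admissible,}\qquad d\le d_0,
\end{equation}
where $d_0$ is small enough that $M_j\approx1$ and that Theorem \ref{T4} gives $\cD\approx d^2$.

If we define $\bar\tau_j$ by $\bar e_j=\frac12|w|^2-\Omega w\cdot Ay+\phi_{\bar g_j}+\bar\tau_j(y)$, then expanding the field energy in the definition of $\cD$ yields
\begin{equation}\label{Dcons}
\cD(g_j,\bar g_j)=\cH(g_j)-\Omega\cJ(g_j)+\int\bar\tau_j\rho_j+\text{terms depending only on $\mu_{g_j}$ and the profile}.
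\end{equation}
The function $\mu_{g_j}$ is conserved. For $\bar g_j=Q_j$ we have $\Omega=0$ and $\bar\tau_j=0$.

The two estimates are the following.

\begin{lemma}\label{Ltide}
Under \eqref{B} and for small $\eps$, we have $|\nabla\tau_j|+|\nabla^2\tau_j|\lesssim\eps^3$ on $2B_j$, and
\[
|U_1|\lesssim\eps^3d,\qquad|\nabla_XU_1|\lesssim\eps^4d,\qquad|X\cdot\nabla_XU_1+3U_1|\lesssim\eps^4d .
\]
\end{lemma}

\begin{proposition}\label{Pconf}
There is $t_0\in(0,1]$, independent of $\eps$, with the following property. Let $I$ be a compact time interval of length at most $t_0$ on which \eqref{B} holds, where the $\nu$-profiles may depend on time and $\bar e_j$ is $C^1$ in $(t,y,w)$. Fix $j$ and let $E=\nabla\phi_{g_j-\bar g_j}$. Suppose that, for some $\eta\in(0,\frac12]$,
\begin{equation}\label{hyp}
d(g_j,\bar g_j)\le\eta\ \text{ on }I,\qquad|D_t\bar e_j|\lesssim|E|+\eta\ \text{ on }I\times\Sigma_j .
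\end{equation}
Then $\int_I|D_t\bar e_j|\dd t\lesssim\eta|\log\eta|$ along every characteristic in $\supp g_j$.
\end{proposition}

At a fixed time, interpolation only gives $\|E\|_{L^\infty}\lesssim\eta^{2/3}$. The gain in Proposition \ref{Pconf} comes from integrating along the characteristic, a device that goes back to Pfaffelmoser and Schaeffer \cite{Pf,Sch}. We apply it to the defect density $h$ instead of $f$.

By \eqref{A2} and \eqref{close}, we have the following criterion for confinement:
\begin{equation}\label{crit}
\text{if $\bar e_j$ has changed by at most $b/2$ along all characteristics in $\supp g_j$, then }\supp g_j\subset\{e_j\le-2b\}.
\end{equation}

\subsection{Proof of Lemma \ref{Ltide}}
On $X_j+2B_j$ we have $|\nabla^2\phi_j^{\ext}|\lesssim\eps^3$, so the first claim follows from \eqref{tide}.

The function $r_i$ has zero mass and zero first moment, and $\|r_i\|_{L^1}\lesssim d$ by \eqref{basic}. Since $\rho_i\otimes\rho_j-\hat\rho_i\otimes\hat\rho_j=r_i\otimes\rho_j+\hat\rho_i\otimes r_j$, the energy $U_1$ is a sum of terms
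\begin{equation}\label{terms}
-\iint\frac{r_i(y)\varrho(y')}{|X_i-X_j+y-y'|}\dd y\dd y',\qquad i\ne j,\quad\varrho\in\{\rho_j,\hat\rho_j\}.
\end{equation}
Expand the kernel in $y-y'$. The terms of order zero and one vanish. The term of order two is $O(d|X_i-X_j|^{-3})$ and homogeneous of degree $-3$ in $X_i-X_j$. The remainder is a function of $X_i-X_j$ of size $O(d|X_i-X_j|^{-4})$, with gradient $O(d|X_i-X_j|^{-5})$. The three bounds follow.\hfill\qedsymbol

\subsection{Proof of Proposition \ref{Pconf}}
We drop the index $j$. In $2B$ the characteristics solve
\[
\ddot y=-\nabla(\phi_{\bar g}+\tau)(y)-E(y).
\]
The right-hand side is bounded. By \eqref{C2} and Lemma \ref{Ltide}, its first term is Lipschitz with a constant $L\lesssim1$. Call a characteristic \emph{relevant} if it meets $\Sigma$ at some time in $I$. Choose $t_0$ so small that $Lt_0^2\le\frac14$ and that relevant characteristics satisfy $y\in2B$ throughout $I$. Let
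\[
\kappa=\sup\Big\{\int_I|E(t,Y(t))|\dd t:\ Y\text{ relevant}\Big\}<\infty .
\]
By \eqref{hyp}, it suffices to show that $\kappa\lesssim\eta|\log\eta|$. We may assume $\kappa\ge\eta$.

\textbf{Step 1.} We show that $h$ is almost transported. We have $\partial_u\mathsf h(\alpha,u)=\alpha-F(u)$, and $g$ is constant along characteristics. Therefore
\[
D_th=(g-\bar g)D_t\bar e .
\]
The cutoff $\one_B$ does not contribute: characteristics with $g>0$ remain in $\Sigma$, and along the others $h$ vanishes near $\partial B$ by \eqref{close}. Label the characteristics by their phase space position at the beginning of $I$, and let $h^\sharp$ be the maximum of $h$ along each of them over $I$. It vanishes unless the characteristic is relevant. Since the flow preserves measure, \eqref{hyp} and \eqref{basic} give
\begin{equation}\label{sharp}
\iint h^\sharp\lesssim\eta^2+\int_I\int\sigma\,(|E|+\eta)\dd y\dd t\lesssim\eta^2 .
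\end{equation}

\textbf{Step 2.} Let $\xi=y-Y$ be the difference of the positions of two relevant characteristics. We claim that
\begin{equation}\label{length}
\int_I\one_{|\xi|\le\ell}\,|\dot\xi|\dd t\lesssim\ell+\kappa\qquad\text{for all }\ell>0 .
\end{equation}
We may suppose that $|\xi|\le\ell$ at some time. With $u=\max_I|\dot\xi|$ we then have $|\xi|\le\ell+ut_0$ on $I$. Since $|\ddot\xi|\le L|\xi|+|E(y)|+|E(Y)|$, the oscillation of $\dot\xi$ on $I$ is at most
\[
Lt_0\ell+2\kappa+\tfrac14u .
\]
If $u\le4(Lt_0\ell+2\kappa)$, then \eqref{length} is immediate. Otherwise the oscillation is at most $u/2$. If $n$ is the direction of $\dot\xi$ at a time when $|\dot\xi|=u$, it follows that $n\cdot\dot\xi\ge u/2\ge|\dot\xi|/2$ on $I$. The integral in \eqref{length} is then at most $2\int_I\one_{|n\cdot\xi|\le\ell}\,n\cdot\dot\xi\dd t\le4\ell$.

\textbf{Step 3.} Fix a relevant characteristic $Y$. We apply \eqref{bath} with $W=\dot Y(t)$, pass to the labels of Step 1, and use \eqref{sharp} and \eqref{length}:
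\begin{equation}\label{morrey}
\int_I\int_{|y-Y|\le\ell}\sigma^2\dd y\dd t\lesssim\int_I\iint\one_{|y-Y|\le\ell}\,|w-\dot Y|\,h\dd y\dd w\dd t\lesssim(\ell+\kappa)\eta^2 .
\end{equation}
Let $\ell_k=2^k\theta\kappa$, with $\theta\in(0,1)$ to be chosen. The function $\sigma$ is bounded and supported in $B$, so
\[
|E(Y)|\le\int\frac{\sigma(y)}{|y-Y|^2}\dd y\le C\ell_0+\sum_{k=1}^{k_0}\frac4{\ell_k^2}\int_{|y-Y|\le\ell_k}\sigma\dd y,\qquad k_0\lesssim\log(2+\ell_0^{-1}).
\]
By the Cauchy--Schwarz inequality and \eqref{morrey}, the integral over $I$ of the $k$-th summand is $\lesssim\ell_k^{-1/2}(\ell_k+\kappa)^{1/2}\eta\lesssim\theta^{-1/2}\eta$. Taking the supremum over $Y$, we obtain
\[
\kappa\le C\theta\kappa+C\theta^{-1/2}\eta\log\Big(2+\frac1{\theta\kappa}\Big).
\]
Fix $\theta$ with $C\theta\le\frac12$. As $\kappa\ge\eta$, this gives $\kappa\lesssim\eta|\log\eta|$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{T1}}
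Take $\bar g_j=Q_j$ and $c_0\le1$. Let $t_*\le\eps^{-3/2}s$ be maximal such that \eqref{B} holds on $[0,t_*]$. We work on this interval.

By \eqref{split} and \eqref{Dcons}, the quantity $\frac12\sum_jM_j|V_j|^2+U(X,\rho)+\cD$ is conserved. Since $|U|\lesssim\eps$, $\cD\ge0$ and $\cD(0)\lesssim\delta^2\le\eps$, this gives $|V_j|\lesssim\eps^{1/2}$.

The $\hat\rho_j$ are radial, so by Newton's theorem $U(X,\hat\rho)$ is exactly the potential energy of the point masses $M_j$ at $X_j$. Thus \eqref{centers} becomes
\begin{equation}\label{error}
M_j\big(q_j''-\cN_j(q)\big)=-\eps^{-2}\nabla_{X_j}U_1=O(\eps^2d),
\end{equation}
and
\begin{equation}\label{exchange}
\frac{\mathrm d}{\mathrm dt}(\cD+U_1)=-\frac{\mathrm d}{\mathrm dt}\Big(\frac12\sum_jM_j|V_j|^2+U(X,\hat\rho)\Big)=V\cdot\nabla_XU_1=O(\eps^{9/2}d).
\end{equation}
Let $d^*(t)=\max_{[0,t]}d$. Integrating \eqref{exchange} and using $|U_1|\lesssim\eps^3d$, we get $d^*(t)^2\lesssim\delta^2+(\eps^3+\eps^{9/2}t)d^*(t)$. Consequently
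\begin{equation}\label{dbound}
d\le\eta:=C\big(\delta+\eps^3(1+s)\big)\qquad\text{on }[0,t_*].
\end{equation}

Next, $D_te_j=-w\cdot(E+\nabla\tau_j)$ and $|\nabla\tau_j|\lesssim\eps^3\lesssim\eta$, so \eqref{hyp} holds. We cover $[0,t_*]$ by intervals of length at most $t_0$. By Proposition \ref{Pconf} and \eqref{defS}, the change of $e_j$ along a characteristic in $\supp g_j$ is
\[
\lesssim(1+\eps^{-3/2}s)\,\eta|\log\eta|\lesssim|\log\eps|\Big(\eta+\eps^{-3/2}\delta s+\eps^{3/2}(s+s^2)\Big)\lesssim c_0+o(1)
\]
as $\eps\to0$. For small $c_0$ and $\eps_0$, \eqref{crit} gives $\supp g_j\subset\{e_j\le-2b\}$, and \eqref{dbound} gives $d\le d_0/2$. The supports and $d$ vary continuously, so $t_*=\eps^{-3/2}s$. This proves \eqref{conf}, and \eqref{force} follows from \eqref{error}.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{T2}}
\textbf{a)} Let $b'$ be half the minimal distance of the bodies along $q^*$ on $[0,S_0]$. For small $\eps$ we have $S\ge S_0$. As long as $|q-q^*|\le b'/4$, the bound \eqref{force} and Gronwall's lemma give $|q-q^*|+|q'-{q^*}'|\lesssim\eps^2\delta+\eps^5$. By continuity this holds on all of $[0,S_0]$.

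\textbf{b)} We show that the tide really deforms the galaxy, and that the deformation acts back on the orbit with a definite sign. Let $T=T_j\ne0$. We work on $0\le s\le s_0$, where $s_0$ is small and independent of $\eps$. There $d\lesssim\eps^3$, and \eqref{tide} gives
\[
\nabla\tau_j(y)=\eps^3\big(Ty+O(s_0+\eps)\big)\qquad\text{on }B_j .
\]
The moment $R=\iint(w\cdot Ty)g_j$ satisfies $|R|\lesssim d\lesssim\eps^3$ and
\[
\dot R=\iint(w\cdot Tw)g_j-\int\rho_j\nabla\phi_{g_j}\cdot Ty-\int\rho_j\nabla\tau_j\cdot Ty .
\]
Since $T$ is trace-free, the first two terms vanish for $g_j=Q_j$, and hence are $O(d)$ by \eqref{basic}. For small $s_0$ and $\eps$ we thus have $\dot R\le Cd-c\eps^3$. The interval $s\in[s_0/4,3s_0/4]$ has length $\eps^{-3/2}s_0/2\to\infty$ in the variable $t$. Therefore the mean of $d$ over it is $\gtrsim\eps^3$, and the mean of $\cD$ is $\gtrsim\eps^6$, with constants independent of $s_0$ once $\eps$ is small.

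As $\delta=0$, \eqref{exchange} gives $\cD+U_1=O(\eps^6s_0)$. By Lemma \ref{Ltide},
\[
X\cdot\nabla_XU_1=3\cD+O\big(\eps^6(s_0+\eps)\big).
\]
Fix $s_0$ small, and $\chi\in C_c^1((0,s_0);[0,1])$ with $\chi=1$ on $[s_0/4,3s_0/4]$. Then \eqref{error} yields
\[
-\int\chi\sum_jm_jq_j\cdot\big(q_j''-\cN_j(q)\big)\dd s=\eps^{-1}\int\chi\,X\cdot\nabla_XU_1\dd s\gtrsim\eps^5 .
\]
On the left we write $q''-\cN(q)=(q-q^*)''-(\cN(q)-\cN(q^*))$ and integrate the first term by parts. This shows that the left-hand side is $\lesssim\|q-q^*\|_{C^1}$.

\textbf{c)} Let $\Psi_s$ be the flow of the two-body problem. Consider the states whose relative position and velocity lie in a small fixed neighborhood of the given orbit. Their relative motion is periodic, with a smoothly varying period, and their center of mass moves linearly. Hence $|D\Psi_s|\lesssim1+s$ at these states. As long as $(q,p)$ is such a state, the nonlinear variation of constants formula
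\[
(q,p)(s)-\Psi_s\big((q,p)(0)\big)=\int_0^sD\Psi_{s-u}\big((q,p)(u)\big)\,\big(0,q''-\cN(q)\big)(u)\dd u
\]
and \eqref{force} bound the error by $C(1+S)^2\eps^2(\delta+\eps^3(1+S))$. We have $(1+S)(\delta+\eps^3(1+S))\lesssim\eps^{3/2}$ and $1+S\lesssim\eps^{-3/4}$, so the error is $O(\eps^{11/4})$. By continuity, $(q,p)$ stays in the neighborhood, and \eqref{A4} holds, up to the time $S$.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{T3}}
\subsubsection*{Preparations}
By \eqref{rot}, $\bar V_j=\Omega A\bar X_j$, and $\bar g_j$ is a profile with
\[
\Phi_j(y)=\phi_{\bar f}(\bar X_j+y)-\tfrac12\Omega^2|A(\bar X_j+y)|^2+c_j\longrightarrow\phi_{Q_j}\quad\text{in }C^1(B_j).
\]
It is thus a $\nu$-profile for small $\eps$. The function $\bar\tau_j$ in \eqref{Dcons} equals $\bar\phi_j^{\ext}(\bar X_j+y)+\Omega^2A^2\bar X_j\cdot y$ up to a constant. This is the tidal potential of the rotating solution, so it satisfies \eqref{tide} with all quantities barred.

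We view $f$ from a frame rotated by an angle $\vartheta(t)$, with $\vartheta(0)=0$, to be chosen below. From now on $X,V,q,p,z,g_j,\tau_j$ refer to $f(t,\mathrm e^{\vartheta A}x,\mathrm e^{\vartheta A}v)$. In the inertial frame this amounts to rotating the profiles, which Proposition \ref{Pconf} allows. We take $b'=\frac12\min_{i\ne j}|\bar q_i-\bar q_j|$. In addition to \eqref{B}, we make the bootstrap assumption $|z|\le\theta$, for a small constant $\theta$.

On $B_j$, the Hessians of $\phi_j^{\ext}(X_j+\cdot)$ and $\bar\phi_j^{\ext}(\bar X_j+\cdot)$ differ by $O(\eps^3(d+|z|))$. This holds for the contribution of each galaxy $k\ne j$ separately, and also with $\hat\rho_k$ in place of $\rho_k$. Using \eqref{tide}, \eqref{terms} and the vanishing moments of $r_j$, we conclude that
\begin{equation}\label{U2}
|\nabla\tau_j-\nabla\bar\tau_j|\lesssim\eps^3(d+|z|),\qquad U_2:=U_1-\sum_j\int\bar\tau_jr_j=O\big(\eps^3d(d+|z|)\big).
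\end{equation}
In the rotated frame, the right-hand sides of \eqref{char} acquire the terms $-\dot\vartheta Ay$ and $-\dot\vartheta Aw$. A direct computation gives
\[
D_t\bar e_j=-(w-\Omega Ay)\cdot(E+\nabla\tau_j-\nabla\bar\tau_j)-(\dot\vartheta-\Omega)\,Ay\cdot\nabla\Phi_j .
\]
Hence \eqref{hyp} holds whenever
\begin{equation}\label{eta}
d+\eps^3|z|+|\dot\vartheta-\Omega|\le\eta\qquad\text{on }I .
\end{equation}
Finally, let
\[
H_\eps(z,M)=\sum_jM_j\big(\tfrac12|p_j|^2-p_j\cdot Aq_j\big)+\eps^{-1}U(q/\eps,\hat\rho).
\]
The quantity $\cH(f)-\Omega\cJ(f)$ is conserved and invariant under the rotations $\mathrm e^{\vartheta A}$. So \eqref{split} and \eqref{Dcons} show that
\begin{equation}\label{jacobi}
\eps H_\eps(z,M)+\cD+U_2\quad\text{is constant in time.}
\end{equation}
Near $(0,m)$, the function $H_\eps$ converges in $C^3$ to the Hamiltonian $H_0$ of \eqref{NB} in the rotating frame, with $z$ measured from $(\bar q,A\bar q)$. Applying \eqref{centers} to the rotating solution gives $\nabla_zH_\eps(0,\bar M)=0$.

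\subsubsection*{Proof of a)}
Summing \eqref{centers} for the rotating solution gives $A\sum_j\bar M_j\bar X_j=0$. After a translation along the axis we have $\sum_j\bar M_j\bar X_j=\sum_j\bar M_j\bar V_j=0$. By \eqref{basic}, $|M-\bar M|\lesssim\delta$. A Galilean transformation therefore achieves $\sum_jM_jq_j=\sum_jM_jp_j=0$ for all times. It leaves the $g_j$ unchanged and preserves the bound $|z(0)|\lesssim\eps^{-1/2}\delta$.

We choose $\vartheta$ so that the azimuth of $q_1-q_2$ is constant, that is,
\[
\dot\vartheta=\eps^{3/2}\,\frac{(p_1-p_2)\cdot A(q_1-q_2)}{|A(q_1-q_2)|^2}=\Omega+O(\eps^{3/2}|z|).
\]
Let $\Gamma_\eps:\R^{12}\to\R^8$ be the differential at $z=0$, $M=\bar M$, with respect to $z$, of
\[
\Big(\sum_jM_jq_j,\ \sum_jM_jp_j,\ \text{azimuth of }q_1-q_2,\ \sum_jM_jp_j\cdot Aq_j\Big),
\]
and let $\Gamma_0$ be its limit as $\eps\to0$. The first three entries are constant in time. By \eqref{split}, the last one changes by $O(\eps^{1/2}(d+\delta))$. Thus
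\begin{equation}\label{constr}
|\Gamma_\eps z|\lesssim\eps^{-1/2}\delta+|z|^2+\eps^{1/2}d .
\end{equation}

The Hessian of $H_0$ at $z=0$ is positive definite on $\ker\Gamma_0$. Indeed, take $\bar q_1-\bar q_2$ along the first axis, and note that $|\bar q_1-\bar q_2|^3=m_1+m_2$. Let $\xi$ and $u$ be the variations of $q_1-q_2$ and $p_1-p_2$. In the center of mass frame, the Hessian is the reduced mass times
\[
|u-A\xi|^2-3\xi_1^2+\xi_3^2 .
\]
The last two constraints read $\xi_2=0$ and $u_2=-\xi_1$, and under them this expression equals $u_1^2+u_3^2+\xi_1^2+\xi_3^2$.

For small $\eps$ and $\theta$, Taylor's formula now gives
\[
c|z|^2-C|\Gamma_\eps z|^2-C\delta^2\le H_\eps(z,M)-H_\eps(0,M)\le C(|z|^2+\delta^2).
\]
Together with \eqref{U2}, \eqref{jacobi} and \eqref{constr}, this implies
\[
\eps|z|^2+d^2\lesssim\delta^2+\eps|z|^4+\eps^2d^2+\eps^3d(d+|z|).
\]
The last three terms can be absorbed, so $\eps^{1/2}|z|+d\lesssim\delta$. In particular, \eqref{eta} holds with $\eta=C\delta$. By Proposition \ref{Pconf}, the change of $\bar e_j$ along a characteristic in $\supp g_j$ up to time $t$ is $\lesssim(1+t)\delta|\log\delta|$. If the constant $c$ in the theorem is small, then \eqref{crit} applies and all bootstrap assumptions are strictly improved. This proves a).

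\subsubsection*{Proof of b)}
We take $\vartheta=\Omega t$ and $g_j(0)=\bar g_j$. Then $M=\bar M$, and \eqref{A2} holds by \eqref{close}. By \eqref{centers} and Lemma \ref{Ltide}, $z'$ equals the Hamiltonian vector field of $H_\eps$ up to an error $O(\eps^2d)$. If $\mathcal L$ is the linearization in the statement, this gives
\begin{equation}\label{zeq}
z'=\mathcal Lz+O\big((\theta+o(1))|z|+\eps^2d\big),\qquad|H_\eps(z,M)'|\lesssim\eps^2d|z|,
\end{equation}
where $o(1)$ refers to $\eps\to0$. By \eqref{U2} and \eqref{jacobi}, the function $\mathcal F=\cD+U_2$ satisfies
\begin{equation}\label{Feq}
\mathcal F(0)=0,\qquad\mathcal F\ge cd^2-C\eps^6|z|^2,\qquad|\mathcal F'|\lesssim\eps^3d|z| .
\end{equation}

We construct a Chetaev function. Choose $\gamma>0$ smaller than the largest real part of an eigenvalue of $\mathcal L$ and different from all such real parts. Split $z=z_++z_-$ according to the unstable and stable subspaces of $\mathcal L-\gamma$, and define the quadratic form
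\[
\mathcal P(z)=2\int_{-\infty}^0|\mathrm e^{u(\mathcal L-\gamma)}z_+|^2\dd u-2\int_0^\infty|\mathrm e^{u(\mathcal L-\gamma)}z_-|^2\dd u .
\]
Then $\nabla\mathcal P(z)\cdot\mathcal Lz\ge2\gamma\mathcal P(z)+|z|^2$. For small $\theta$ and $\eps$, it follows from \eqref{zeq} and \eqref{Feq} that $\chi=\mathcal P(z)-\mathcal F$ obeys
\begin{equation}\label{chet}
\chi'\ge2\gamma\chi+2\gamma\mathcal F+\tfrac34|z|^2-C\eps^2d|z|\ge2\gamma\chi+\tfrac12|z|^2,\qquad\chi\le C|z|^2-cd^2 .
\end{equation}

Let $z(0)=z_+(0)\ne0$ be arbitrarily small, so that $\chi(0)\approx|z(0)|^2$. Let $[0,s_*]$ be the maximal interval on which \eqref{B} and $|z|\le\theta$ hold. By \eqref{chet}, $s_*$ is finite and
\[
\mathrm e^{2\gamma s_*}|z(0)|^2+\int_0^{s_*}\mathrm e^{2\gamma(s_*-s)}|z|^2\dd s\lesssim\theta^2 .
\]
Moreover $\chi>0$, so $d\lesssim|z|$, and then $|z'|\lesssim|z|$ by \eqref{zeq}. The Cauchy--Schwarz inequality therefore gives
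\[
\max_{[0,s]}|z|+\int_0^s|z|\lesssim\mathrm e^{-\gamma(s_*-s)}\qquad\text{for }s\le s_* .
\]
Integrating \eqref{Feq} as in the proof of \eqref{dbound}, we find $d(s)\lesssim\eps^3\mathrm e^{-\gamma(s_*-s)}$. Thus \eqref{eta} holds with $\eta=C\eps^3\mathrm e^{-\gamma(s_*-s)}$, evaluated at the right endpoint of $I$. We sum Proposition \ref{Pconf} over consecutive intervals. The total change of $\bar e_j$ along a characteristic in $\supp g_j$ is then
\[
\lesssim\eps^{-3/2}\int_0^\infty\eps^3\mathrm e^{-\gamma u}(|\log\eps|+u)\dd u\lesssim\eps^{3/2}|\log\eps|,
\]
however large $s_*$ is. By \eqref{crit}, \eqref{B} holds with room to spare at $s_*$, and so $|z(s_*)|=\theta$.

It remains to take the symmetries into account. At the time $s_*$ we have $\mathcal P(z)\ge\mathcal F\ge-C\eps^6|z|^2$, which forces $|z_+|\ge c\theta$. The $\mathbb G$-orbit of $(\bar q,A\bar q)$ is a closed submanifold of $\R^{6N}$. Its tangent vectors at this point generate solutions of $z'=\mathcal Lz$ that grow at most linearly, because the symmetries map solutions of \eqref{NB} to solutions. These vectors therefore satisfy $z_+=0$. Hence the distance from $(\bar q,A\bar q)+z(s_*)$ to the orbit is at least $c\theta-C\theta^2$. Since $\mathbb G$ acts by isometries and $(\eps\bar X,\eps^{-1/2}\bar V)\to(\bar q,A\bar q)$, we obtain, at $t=\eps^{-3/2}s_*$,
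\[
\inf_{G\in\mathbb G}|z(f(t)\circ G)|\ge c\theta-C\theta^2-o(1).
\]
Fixing $\theta$ small and then taking $\eps$ small completes the proof.\hfill\qedsymbol

\begin{thebibliography}{99}
\bibitem{BT} J.~Binney and S.~Tremaine, \emph{Galactic Dynamics}, 2nd ed., Princeton University Press, 2008.
\bibitem{CDD} J.~Campos, M.~del Pino and J.~Dolbeault, Relative equilibria in continuous stellar dynamics, \emph{Comm. Math. Phys.} 300 (2010); arXiv:1001.4866.
\bibitem{Da} T.~Damour, The problem of motion in Newtonian and Einsteinian gravity, in \emph{Three Hundred Years of Gravitation}, Cambridge University Press, 1987.
\bibitem{FTY} J.~Fr\"ohlich, T.-P.~Tsai and H.-T.~Yau, On the point-particle (Newtonian) limit of the non-linear Hartree equation, \emph{Comm. Math. Phys.} 225 (2002).
\bibitem{GL} Y.~Guo and Z.~Lin, Unstable and stable galaxy models, \emph{Comm. Math. Phys.} 279 (2008).
\bibitem{GR1} Y.~Guo and G.~Rein, Stable steady states in stellar dynamics, \emph{Arch. Ration. Mech. Anal.} 147 (1999).
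\bibitem{GR2} Y.~Guo and G.~Rein, A non-variational approach to nonlinear stability in stellar dynamics applied to the King model, \emph{Comm. Math. Phys.} 271 (2007).
\bibitem{JS} J.~Jang and J.~Seok, On uniformly rotating binary stars and galaxies, \emph{Arch. Ration. Mech. Anal.} 244 (2022).
\bibitem{KMR} J.~Krieger, Y.~Martel and P.~Rapha\"el, Two-soliton solutions to the three-dimensional gravitational Hartree equation, \emph{Comm. Pure Appl. Math.} 62 (2009).
\bibitem{Le} M.~Lemou, Extended rearrangement inequalities and applications to some quantitative stability results, \emph{Comm. Math. Phys.} 348 (2016).
\bibitem{LMR} M.~Lemou, F.~M\'ehats and P.~Rapha\"el, Orbital stability of spherical galactic models, \emph{Invent. Math.} 187 (2012); arXiv:1007.4095.
\bibitem{LP} P.-L.~Lions and B.~Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, \emph{Invent. Math.} 105 (1991).
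\bibitem{Lo} G.~Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, \emph{J. Math. Pures Appl.} 86 (2006).
\bibitem{MP} C.~Marchioro and M.~Pulvirenti, Vortices and localization in Euler flows, \emph{Comm. Math. Phys.} 154 (1993).
\bibitem{Mc} R.~J.~McCann, Stable rotating binary stars and fluid in a tube, \emph{Houston J. Math.} 32 (2006).
\bibitem{Me} D.~Meyer, Long time confinement of multiple concentrated vortices, arXiv preprint, 2025.
\bibitem{MS} S.~Miao and S.~Shahshahani, On tidal energy in Newtonian two-body motion, \emph{Camb. J. Math.} 7 (2019).
\bibitem{Pf} K.~Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, \emph{J. Differential Equations} 95 (1992).
\bibitem{Sch} J.~Schaeffer, Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions, \emph{Comm. Partial Differential Equations} 16 (1991).
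\bibitem{SM} C.~L.~Siegel and J.~K.~Moser, \emph{Lectures on Celestial Mechanics}, Springer, 1971.
\bibitem{Wu1} Y.~Wu, Existence of multisoliton solutions of the gravitational Hartree equation in three dimensions, arXiv:2407.18686.
\bibitem{Wu2} Y.~Wu, Finite-time stability of two-soliton solutions of the Hartree equation with elliptic trajectories, arXiv:2607.01806.
\end{thebibliography}

\end{document}
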